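# The approximation property for SL₃(ℤ): the reduced C\*-algebra and the sharp L_p range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced C\*-algebra of $\mathrm{SL}_3(\mathbb Z)$ fails Grothendieck's approximation property. We also prove that the noncommutative $L_p$-space of this group has the approximation property if and only if $4/3\le p\le4$, and that in this range it has the completely contractive approximation property. For $\mathrm{SL}_n(\mathbb Z)$, the approximation property fails whenever $|1/p-1/2|>1/(2n-2)$. Consequently, the factor of a lattice in $\mathrm{PSL}_n(\mathbb R)$, $n\ge4$, does not embed in the von Neumann algebra of any discrete subgroup of $\mathrm{SL}_3$ over a local field.

## 1. Introduction

Let $\Gamma$ be a discrete group with left regular representation $\lambda$, reduced C\*-algebra $C^*_\lambda(\Gamma)$, von Neumann algebra $\mathcal L\Gamma$ and trace $\tau$. A function $\varphi$ on $\Gamma$ defines a Fourier multiplier $M_\varphi\lambda_g=\varphi(g)\lambda_g$. The completely bounded norm of a map $S$ on $L_p(\mathcal L\Gamma)$ is the supremum over $d$ of the norms of $\mathrm{id}\otimes S$ on $L_p(\mathbb M_d\otimes\mathcal L\Gamma)$ [13].

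A Banach space has the *approximation property* (AP) if its identity is a limit of finite rank operators, uniformly on compact sets. An operator space has the *completely contractive approximation property* (CCAP) if these operators can be taken completely contractive. The operator space approximation property (OAP) lies between the two: CCAP ⇒ OAP ⇒ AP.

Neuwirth and Ricard [9] showed that, for amenable groups, $M_\varphi$ has the same completely bounded norm as the Schur multiplier $(\varphi(gh^{-1}))_{g,h}$ on the Schatten class $S_p$. A main reason for seeking such a theorem beyond amenable groups has been to decide whether $L_p$ Fourier series on higher rank lattices admit a summation method. We settle that question for $\mathrm{SL}_3(\mathbb Z)$.

### Previous results

Enflo [2] constructed the first Banach space without the AP, and Szankowski [15] proved that $B(\ell_2)$ fails it. The algebra $C^*_\lambda(\mathrm{SL}_3(\mathbb Z))$ has been a candidate for the first natural separable example. De la Salle records this problem as open in [14].

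Lafforgue and de la Salle [8] proved that this algebra fails the OAP, as does $L_p(\mathcal L\,\mathrm{SL}_3(\mathbb Z))$ when $|1/p-1/2|>1/4$. De Laat and de la Salle [5] proved failure of the OAP for $\mathrm{SL}_{2d-1}(\mathbb Z)$ when $|1/p-1/2|>1/(2d)$. These arguments pass to the Lie group and need complete boundedness. Failure of the *uniform* AP, also a weaker conclusion than failure of the AP, was recently proved for the $L_p$-spaces, $p\neq2$, of all von Neumann algebras that are not subhomogeneous [17].

In the positive direction, [14, Question 1.1] asks whether $L_p(\mathcal L\,\mathrm{SL}_{2d-1}(\mathbb Z))$ has the OAP for some $p\ne2$, and whether it does for all $|1/p-1/2|\le1/(2d)$. The recent preprint [16] announces sharp exponents for approximation by *Schur* multipliers on $\mathrm{SL}_3$. I have not seen its full text and claim no priority for that version of the problem. Schur estimates do not in general give Fourier estimates: González-Pérez, Parcet, Pérez García and Wang [3] proved that Neuwirth–Ricard transference fails for groups containing a nonabelian free group.

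### New results

**Theorem 1.** *Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$.*

*(a) The Banach space $C^*_\lambda(\Gamma)$ fails the AP.*

*(b) For $1\le p<\infty$, the space $L_p(\mathcal L\Gamma)$ has the AP if and only if $4/3\le p\le4$. In that range it has the CCAP.*

The case $p=1$ says that the Fourier algebra of $\mathrm{SL}_3(\mathbb Z)$ fails the AP. Theorem 1 follows at once from the next two theorems.

**Theorem 2.** *Let $\Gamma$ be a discrete subgroup of a finite product $\prod_i\mathrm{SL}_3(F_i)$, where the $F_i$ are local fields. There are finitely supported functions $\varphi_j$ on $\Gamma$, tending pointwise to $1$, such that each $M_{\varphi_j}$ is completely contractive on $L_p(\mathcal L\Gamma)$ for all $4/3\le p\le4$. In particular, these spaces have the CCAP.*

**Theorem 3.** *Let $n\ge3$ and $1\le p<\infty$, with*
$$\Big|\frac1p-\frac12\Big|>\frac1{2(n-1)}.$$

*(a) If a discrete group $\Lambda$ contains a finite index subgroup of $\mathrm{SL}_n(\mathbb Z)$, then $C^*_\lambda(\Lambda)$, the full algebra $C^*(\Lambda)$ and $L_p(\mathcal L\Lambda)$ fail the AP.*

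*(b) If $p>1$ and $\Lambda$ is any lattice in $\mathrm{SL}_n(\mathbb R)$, then $L_p(\mathcal L\Lambda)$ fails the OAP.*

Thus both parts of [14, Question 1.1] have a positive answer for $d=2$, and the second part has a negative answer for every $d\ge3$. The exponent $4$ now separates $\mathrm{SL}_3$ from all larger $\mathrm{SL}_n$.

**Corollary 4.** *Let $\Gamma$ be as in Theorem 2 and let $\Lambda$ be a lattice in $\mathrm{PSL}_n(\mathbb R)$, $n\ge4$. There is no nonzero normal $\ast$-homomorphism $\mathcal L\Lambda\to\mathbb M_d\otimes\mathcal L\Gamma$, for any $d$. For $\Lambda=\mathrm{PSL}_n(\mathbb Z)$, the Banach space $L_4(\mathcal L\Lambda)$ is not isomorphic to a complemented subspace of $L_4(\mathcal L\Gamma)$.*

In particular, $\mathcal L\,\mathrm{SL}_3(\mathbb Z)\not\cong\mathcal L\,\mathrm{PSL}_n(\mathbb Z)$ for $n\ge4$. A solution of Connes' rigidity problem for higher rank arithmetic lattices was announced in October 2026 [18], so I claim only an independent proof of this non-isomorphism.

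### Methods

Theorem 2 rests on an explicit semigroup. For every subgroup $\Gamma$ of $\mathrm{SL}_3(\mathbb C)$ and every $t>0$, we show that the symbol
$$g\longmapsto\Big(\frac{3}{\|g\|_{\rm HS}\,\|g^{-1}\|_{\rm HS}}\Big)^{t}$$
is completely contractive on $L_4(\mathcal L\Gamma)$. The proof writes the derivative of $\|x\|_4^4$ along the semigroup as minus a sum of nonnegative terms. It uses the Lorentzian signature of the mixed discriminant, familiar from Alexandrov's inequality. The passage to finite supports by analytic continuation is borrowed from the theory of weak amenability [1, 11].

For Theorem 3 we follow Enflo's strategy of constructing a convergent sequence of averaged traces. We average over boxes of unipotent matrices and enlarge them inside Heisenberg subgroups. This idea comes from Oppenheim's proof of Banach property (T) [10]; see also [6]. Here each enlargement is reduced to a scalar estimate on an *abelian* subgroup, in the spirit of Lafforgue [7]. This reduction removes the need for complete boundedness. The exponent $2+2/(n-2)$ that results already occurs in the rigidity theorem for radial multipliers in [12].

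## 2. Completely contractive multipliers on $L_4$

### 2.1. Cubic lengths

A real symmetric kernel $k$ on a set is of *negative type* if
$$\sum_{b,c}\alpha(b)\overline{\alpha(c)}\,k(b,c)\le0$$
for every finitely supported complex function $\alpha$ with sum zero. We impose no condition on the diagonal. If $k_0$ is real and positive definite, then $f(b)+f(c)-k_0(b,c)$ is of negative type for every real function $f$.

**Definition.** A *cubic length* on a group $G$ is a function $T:G^3\to\mathbb R$ such that:

1. $T$ is symmetric and invariant under simultaneous left translation;
2. $T(e,e,e)=0$;
3. $T(e,\cdot,\cdot)$ is of negative type.

We associate with it
$$\ell(g)=T(e,e,g)+T(e,g,g),\qquad \ell(a,b)=\ell(a^{-1}b)=T(a,a,b)+T(a,b,b).$$

By invariance, $T(a,a,a)=0$ and $T(a,\cdot,\cdot)$ is of negative type for every $a$. Extend $T$ trilinearly to formal complex linear combinations of group elements. Then
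$$\ell(a,b)=-T(a+b,a-b,a-b)\ge0. \tag{2.1}$$

**Lemma 2.1.** *For every local field $F$, the group $\mathrm{SL}_3(F)$ has a cubic length with*
$$\ell(g)=\log\frac{\|g\|_{\rm HS}^2}{3}+\log\frac{\|g^{-1}\|_{\rm HS}^2}{3}$$
*if $F=\mathbb R$ or $\mathbb C$, and with $\ell(g)=\log\|g\|+\log\|g^{-1}\|$ otherwise. In the second case $\|g\|$ is the largest absolute value of an entry.*

*Proof.* Suppose first that $F=\mathbb R$ or $\mathbb C$. Let $D$ be the mixed discriminant: the symmetric trilinear form on $3\times3$ matrices with $D(P,P,P)=\det P$. It is invariant under applying $P\mapsto gPg^*$, $g\in\mathrm{SL}_3(F)$, to all three arguments. Moreover,
$$D(I,P,Q)=\tfrac16\big(\operatorname{Tr}P\operatorname{Tr}Q-\operatorname{Tr}PQ\big). \tag{2.2}$$
On positive invertible matrices, $k(P,Q)=\operatorname{Tr}(PQ)/(\operatorname{Tr}P\operatorname{Tr}Q)$ is a positive definite kernel with values in $(0,1)$. By invariance, we may therefore define
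$$T(a,b,c)=\log D(aa^*,bb^*,cc^*).$$
Conditions 1 and 2 are clear. Condition 3 follows from the Schur product theorem and the expansion
$$\log D(I,P,Q)=\log\operatorname{Tr}P+\log\operatorname{Tr}Q-\log6-\sum_{j\ge1}\frac{k(P,Q)^j}{j}.$$
If $\det P=1$, then (2.2) gives $D(I,I,P)=\frac13\operatorname{Tr}P$ and $D(I,P,P)=\frac13\operatorname{Tr}P^{-1}$. This is the formula for $\ell$.

Now let $F$ be nonarchimedean, with ring of integers $\mathcal O$. Give $F^3$ and $\bigwedge^2F^3$ their maximum norms, and put
$$T(a,b,c)=\log\max\{|\det(x,y,w)|:x\in a\mathcal O^3,\ y\in b\mathcal O^3,\ w\in c\mathcal O^3\}.$$
Conditions 1 and 2 are again clear. Also $e^{T(e,b,c)}$ is the maximum of $\|x\wedge y\|$ over $x\in b\mathcal O^3$ and $y\in c\mathcal O^3$. Thus $T(e,e,g)=\log\|g\|$, and the cofactor formula gives $T(e,g,g)=\log\|g^{-1}\|$.

Given $w\in F^3$, choose a coordinate functional $f$ with $|f(w)|=\|w\|$. The identity
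$$f(w)\,x\wedge y=(f(w)x-f(x)w)\wedge y+f(x)\,w\wedge y$$
shows that
$$\|w\|\,\|x\wedge y\|\le\max\big(\|y\|\,\|x\wedge w\|,\ \|x\|\,\|w\wedge y\|\big).$$
Put $\delta(b,c)=e^{T(e,b,c)}/(\|b\|\|c\|)\in(0,1]$. Taking $w\in a\mathcal O^3$ with $\|w\|=\|a\|$ gives
$$\delta(b,c)\le\max(\delta(b,a),\delta(a,c)).$$
Each relation $\{\delta\le r\}$ is therefore symmetric and transitive, so its indicator is a positive definite kernel. Hence so is $-\log\delta=\int_0^1\mathbf 1_{\{\delta\le r\}}\,dr/r$. This proves condition 3. ∎

### 2.2. An identity for quadrilaterals

**Lemma 2.2.** *Let $T$ be a cubic length, let $u_1,u_2,v_1,v_2\in G$, and let $z=1+is$ with $s\in\mathbb R$. Put*
$$\sigma=\tfrac12(\bar zu_1+zu_2),\qquad \rho=\tfrac12(\bar zv_1+zv_2),$$
$$A=-T(u_1+u_2,\ v_1-\sigma,\ v_2-\bar\sigma),\qquad B=-T(v_1+v_2,\ u_1-\rho,\ u_2-\bar\rho),$$
*where the bar conjugates coefficients. Then*
$$P_z:=z\,\ell(u_1,v_1)+\bar z\,\ell(u_2,v_1)+z\,\ell(u_2,v_2)+\bar z\,\ell(u_1,v_2)$$
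*satisfies*
$$P_z=2A+2B+\frac{3-s^2}{2}\big(\ell(u_1,u_2)+\ell(v_1,v_2)\big). \tag{2.3}$$

*Proof.* Treat the four letters as commuting indeterminates. Since $T$ is symmetric, $[abc]=T(a,b,c)$ defines a linear functional on homogeneous cubic polynomials in them. Set
$$U=u_1+u_2,\quad u=u_1-u_2,\quad V=v_1+v_2,\quad v=v_1-v_2.$$
From $\ell(u_j,v_k)=[u_j^2v_k+u_jv_k^2]$ we get
$$P_z=\tfrac12\big[(U^2+u^2)V+U(V^2+v^2)\big]+is\big[(U+V)uv\big].$$
We have $2(v_1-\sigma)=(V-U)+(v+isu)$ and $2(v_2-\bar\sigma)=(V-U)-(v+isu)$. Together with the symmetric formulas for $\rho$, these give
$$4A=\big[U\big((v+isu)^2-(U-V)^2\big)\big],\qquad 4B=\big[V\big((u+isv)^2-(U-V)^2\big)\big].$$
Subtracting,
$$P_z-2A-2B=\tfrac12\big[U^3+V^3+s^2(Uu^2+Vv^2)\big].$$
Finally, $[u_1^3]=[u_2^3]=0$, so $[U^3]=3\ell(u_1,u_2)$ and $[Uu^2]=-\ell(u_1,u_2)$. The same holds for $V$ and $v$. ∎

**Proposition 2.3.** *Let $\ell$ be associated with a cubic length on a discrete group $\Gamma$. For $|\arg\zeta|\le\pi/3$, the multiplier $M_{e^{-\zeta\ell}}$ is completely contractive on $L_4(\mathcal L\Gamma)$.*

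*Proof.* Let $x=\sum_gx_g\otimes\lambda_g$ be a finite sum with $x_g\in\mathbb M_d$. Write $x(u,v)=x_{u^{-1}v}$, and define a function on $\Gamma^4$ by
$$w_x(u_1,u_2,v_1,v_2)=\operatorname{Tr}\big(x(u_1,v_1)\,x(u_2,v_1)^*\,x(u_2,v_2)\,x(u_1,v_2)^*\big).$$
It is invariant under simultaneous left translation and is supported on finitely many orbits. Let $\sum'$ denote summation over these orbits. We may use either the representatives with $u_1=e$ or those with $v_1=e$. Expanding the trace gives
$$\|x\|_4^4=(\operatorname{Tr}\otimes\tau)(xx^*xx^*)={\sum}'w_x.$$

Fix $z=1+is$ with $|s|\le\sqrt3$. We claim that
$${\sum}'P_z\,w_x\ge0. \tag{2.4}$$
Each term of (2.3) is translation invariant, so we can treat the terms separately.

For fixed $u_1,u_2$, we have
$$w_x=\operatorname{Tr}(Y_{v_1}Y_{v_2}^*),\qquad Y_v=x(u_1,v)x(u_2,v)^*.$$
Thus $w_x$ is a finite sum of kernels $c(v_1)\overline{c(v_2)}$ with $c$ finitely supported. For such a $c$, the combination $\alpha=\sum_vc(v)(v-\sigma)$ has coefficient sum zero, because $\sigma$ has coefficient sum one. Hence
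$$\sum_{v_1,v_2}A\,c(v_1)\overline{c(v_2)}=-T(u_1,\alpha,\bar\alpha)-T(u_2,\alpha,\bar\alpha)\ge0.$$
Also $\sum_{v_1,v_2}c(v_1)\overline{c(v_2)}\ge0$. Taking $u_1=e$, summing over $u_2$ and using (2.1), we obtain
$${\sum}'A\,w_x\ge0,\qquad {\sum}'\ell(u_1,u_2)\,w_x\ge0.$$

For fixed $v_1,v_2$, cyclicity of the trace gives
$$w_x=\operatorname{Tr}(Z_{u_1}Z_{u_2}^*),\qquad Z_u=x(u,v_2)^*x(u,v_1).$$
The same argument, now with $v_1=e$, gives $\sum'B\,w_x\ge0$ and $\sum'\ell(v_1,v_2)\,w_x\ge0$. Since $s^2\le3$, this proves (2.4).

Put $x^t=(\mathrm{id}\otimes M_{e^{-tz\ell}})x$. Then $w_{x^t}=e^{-tP_z}w_x$. Applying (2.4) to $x^t$ yields
$$\frac{d}{dt}\|x^t\|_4^4=-{\sum}'P_z\,w_{x^t}\le0.$$
Every $\zeta$ in the sector has the form $tz$ with $t\ge0$, and finite sums are dense in $L_4$. ∎

### 2.3. Proof of Theorem 2

Add the cubic lengths of Lemma 2.1 over the factors and restrict to $\Gamma$. The result is a cubic length on $\Gamma$.

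We first check that $e^{-t\ell}$ is summable for large $t$. On $\prod_i\mathbb M_3(F_i)$, take the maximum of the submultiplicative norms in Lemma 2.1. Each logarithm in that lemma is nonnegative, so $\|g^{\pm1}\|\le\sqrt3\,e^{\ell(g)}$. By discreteness there is $\varepsilon>0$ with $\|g-1\|\ge\varepsilon$ for all $g\in\Gamma\setminus\{e\}$. The elements of $\Gamma$ with $\|g\|,\|g^{-1}\|\le R$ are therefore $\varepsilon/R$-separated. Comparing additive Haar measures of balls shows that their number is at most polynomial in $R$. Summability follows.

Let $\mathcal B$ be the Banach space of completely bounded maps on $L_4(\mathcal L\Gamma)$. Let $\mathcal B_0$ be the norm closure in $\mathcal B$ of the multipliers with finitely supported symbol. A point mass defines a complete contraction, so $M_{e^{-t\ell}}\in\mathcal B_0$ for all large real $t$.

By Proposition 2.3, the map $\zeta\mapsto M_{e^{-\zeta\ell}}\in\mathcal B$ is bounded on the open sector $|\arg\zeta|<\pi/3$. It is holomorphic when tested against the functionals
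$$S\longmapsto(\operatorname{Tr}\otimes\tau)\big(y\,(\mathrm{id}\otimes S)(x)\big),$$
where $x,y$ are finite sums with matrix coefficients. These functionals form a norming family, so the map is holomorphic in norm. The identity theorem in $\mathcal B/\mathcal B_0$ now shows that $M_{e^{-t\ell}}\in\mathcal B_0$ for every $t>0$.

Choose finitely supported $\psi_j$ with $\|M_{\psi_j}-M_{e^{-\ell/j}}\|_{\mathcal B}\le1/j$, and put $\varphi_j=\psi_j/(1+1/j)$. Then $\varphi_j\to1$ pointwise, and $M_{\varphi_j}$ is completely contractive on $L_4$.

By duality, $M_{\bar\varphi_j}$ is completely contractive on $L_{4/3}$. Entrywise conjugation $\sum x_g\otimes\lambda_g\mapsto\sum\bar x_g\otimes\lambda_g$ is isometric, so the same holds for $M_{\varphi_j}$. Interpolation gives all $p\in[4/3,4]$. By density and contractivity, $M_{\varphi_j}$ tends to the identity uniformly on compact subsets of $L_p$. ∎

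## 3. Averages on $\mathrm{SL}_n(\mathbb Z)$

Throughout this section,
$$\Gamma=\mathrm{SL}_n(\mathbb Z),\qquad m=n-2\ge1,\qquad 2+\frac2m<q<\infty.$$
Constants $C$ and $c\in(0,1]$ depend only on $n$ and $q$, and $C$ may change from line to line.

For $\psi:\mathbb Z^{m+1}\to\mathbb C$, let $\|\psi\|_{M_q}$ be its ordinary Fourier multiplier norm on the scalar space $L_q(\mathbb T^{m+1})$. By duality and interpolation, this norm is a nondecreasing function of $|1/q-1/2|$. For $\varphi:\Gamma\to\mathbb C$, define
$$[\varphi]_q=\sup_{g,h,\iota}\big\|k\mapsto\varphi(g\,\iota(k)\,h)\big\|_{M_q},$$
where $g,h\in\Gamma$ and $\iota:\mathbb Z^{m+1}\to\Gamma$ runs over injective homomorphisms. Such homomorphisms exist, so $\|\varphi\|_\infty\le[\varphi]_q$.

All measures below are finitely supported. Their products are convolutions, and group elements are identified with point masses. Put
$$\langle\nu,\varphi\rangle=\sum_g\nu(g)\varphi(g),\qquad\|\nu\|_*=\sup\{|\langle\nu,\varphi\rangle|:[\varphi]_q\le1\}.$$
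Write $\nu^{\mathsf T}$ for the image of $\nu$ under matrix transposition. Translations and transposition preserve $[\,\cdot\,]_q$, so
$$\|\nu\|_*\le\|\nu\|_1,\qquad\|\alpha\nu\beta\|_*\le\|\alpha\|_1\|\nu\|_*\|\beta\|_1,\qquad\|\nu^{\mathsf T}\|_*=\|\nu\|_*. \tag{3.1}$$

The aim of this section is the following statement.

**Proposition 3.1.** *There are finitely supported probability measures $\mu_r$ on $\Gamma$ such that*
$$\max_g\mu_r(g)\to0\qquad\text{and}\qquad\sum_r\|\mu_{r+1}-\mu_r\|_*<\infty.$$

### 3.1. A scalar estimate

Let $I_N=\{0,\dots,N-1\}$, and put $\omega_N=\frac1{2N}\mathbf 1_{I_{2N}}-\frac1N\mathbf 1_{I_N}$.

**Lemma 3.2.** *Let $Q(s)=\sum_{k=1}^m\epsilon_k\binom{s_k}{2}$ with $\epsilon_k=\pm1$, and let*
$$\nu=N^{-m}\sum_{s\in I_N^m}\sum_t\omega_N(t)\,\delta_{(s,\,t+Q(s))}.$$
*Then $|\langle\nu,\psi\rangle|\le CN^{-c}\|\psi\|_{M_q}$ for every $\psi:\mathbb Z^{m+1}\to\mathbb C$.*

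*Proof.* Put $\kappa=m(q-2)/2$. Decreasing $q$ towards $2+2/m$ only strengthens the assertion, so we may assume that $1<\kappa<q-1$.

Write $\mathrm e(\theta)=e^{2\pi i\theta}$. The trigonometric polynomial with coefficients $\nu$ is
$$F(\xi,\theta)=h(\theta)\prod_{k=1}^mG(\xi_k,\epsilon_k\theta),$$
where
$$h(\theta)=\frac{\mathrm e(N\theta)-1}{2N}\sum_{t\in I_N}\mathrm e(t\theta),\qquad G(\xi,\theta)=\frac1N\sum_{s\in I_N}\mathrm e\Big(s\xi+\binom s2\theta\Big).$$
For $0<|\theta|\le1/2$, set $y=N|\theta|$. Then $|h(\theta)|\le C\min(y,1/y)$. Van der Corput's second derivative test [4, Theorem 2.2] gives
$$|G(\xi,\theta)|\le\frac CN\big(N|\theta|^{1/2}+|\theta|^{-1/2}\big)\le CN^{-1/2}\max(y,1/y)^{1/2}.$$
Since $\int_0^1|G(\xi,\theta)|^2d\xi=1/N$, it follows that
$$\int_0^1|G(\xi,\theta)|^q\,d\xi\le CN^{-q/2}\max(y,1/y)^{(q-2)/2}.$$
As $q-\kappa>1$, we obtain
$$\|F\|_q^q\le CN^{-mq/2-1}\int_0^\infty\min(y,1/y)^{q-\kappa}\,dy\le CN^{-mq/2-1}.$$

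The support of $\nu$ lies in the box $I_N^m\times\{t:|t|\le(m+2)N^2\}$. Let $W$ be the Dirichlet kernel of this box, and let $q'$ be the conjugate exponent. The Dirichlet kernel of an interval of $J$ integers has $L_{q'}$-norm at most $CJ^{1/q}$, so $\|W\|_{q'}\le CN^{(m+2)/q}$. Therefore
$$|\langle\nu,\psi\rangle|=\Big|\int(M_\psi F)\overline W\Big|\le\|\psi\|_{M_q}\|F\|_q\|W\|_{q'}\le CN^{(1-\kappa)/q}\|\psi\|_{M_q}.\qquad∎$$

### 3.2. Doubling an average in a Heisenberg subgroup

Let $e_{ij}(s)=1+sE_{ij}$, $i\ne j$, be the elementary matrices. Let $U_{ij}(H)$ be the uniform probability measure on $\{e_{ij}(s):s\in I_H\}$.

Fix $i\ne j$. For each of the $m$ indices $k\notin\{i,j\}$, let $(x_k,y_k)$ be either $(e_{ik},e_{kj})$ or $(e_{kj},e_{ik})$. The choice may depend on $k$. Subgroups with different indices $k$ commute, all of them commute with $e_{ij}$, and
$$x_k(a)y_k(b)=y_k(b)x_k(a)e_{ij}(\epsilon_kab),\qquad\epsilon_k=\pm1. \tag{3.2}$$

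**Lemma 3.3.** *Let $N,H,A_k,B_k$ be powers of $2$ such that, for every $k\notin\{i,j\}$,*
$$1\le N\le A_k,B_k\qquad\text{and}\qquad N\le H\le A_kB_k/N.$$
*Let $\alpha,\beta$ be probability measures with*
$$\|\alpha\,x_k(a)-\alpha\|_1\le\frac2N\quad(0\le a\le A_k),\qquad\|y_k(b)\,\beta-\beta\|_1\le\frac2N\quad(0\le b\le B_k).$$
*Then*
$$\big\|\alpha\,\big(U_{ij}(2H)-U_{ij}(H)\big)\,\beta\big\|_*\le CN^{-c}.$$

*Proof.* The integer $J=H/N$ is a power of $2$ and is at most $(A_k/N)(B_k/N)$. So we can write $J=a_kb_k$ with positive integers $a_k\le A_k/N$ and $b_k\le B_k/N$. Define
$$\iota(s,t)=e_{ij}(Jt)\prod_k\big(x_k(a_k)y_k(b_k)\big)^{s_k}.$$
The factors commute, so $\iota:\mathbb Z^{m+1}\to\Gamma$ is a homomorphism. It is injective: the matrix entry corresponding to $x_k$ is $a_ks_k$, and $\iota(0,t)=e_{ij}(Jt)$.

Put $\mathbf x(s)=\prod_kx_k(a_ks_k)$ and $\mathbf y(s)=\prod_ky_k(b_ks_k)$. By (3.2),
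$$\mathbf x(s)\,e_{ij}(Jt)\,\mathbf y(s)=\iota(s,t+Q(s)), \tag{3.3}$$
with $Q$ as in Lemma 3.2. Also
$$\Theta:=U_{ij}(2H)-U_{ij}(H)=U_{ij}(J)\sum_t\omega_N(t)\,e_{ij}(Jt).$$

For $s\in I_N^m$, the hypotheses give $\|\alpha\,\mathbf x(s)-\alpha\|_1\le2m/N$ and $\|\mathbf y(s)\beta-\beta\|_1\le2m/N$. Hence $\alpha\Theta\beta$ is within $8m/N$, in $\ell_1$-norm, of
$$N^{-m}\sum_{s\in I_N^m}\alpha\,\mathbf x(s)\,\Theta\,\mathbf y(s)\,\beta=\alpha\,U_{ij}(J)\,\iota(\nu)\,\beta.$$
Here $\iota(\nu)$ is the image of the measure in Lemma 3.2, and the equality is (3.3). That lemma gives $\|\iota(\nu)\|_*\le CN^{-c}$. Now apply (3.1). ∎

### 3.3. Inserting an elementary matrix

Put $K=3n$, and let $N\ge2$ be a power of $2$. Call a probability measure $\alpha$ on $\Gamma$ *$N$-good* if
$$\|\alpha\,e_{ab}(s)-\alpha\|_1\le1/N\qquad\text{whenever }a<b\text{ and }|s|\le N^{K(b-a)-2}.$$
If $\beta^{\mathsf T}$ is $N$-good, then $\beta$ has the corresponding almost invariance on the left under lower triangular elementary matrices.

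The next lemma inserts, between two such measures, an elementary matrix larger than the definition allows.

**Lemma 3.4.** *Let $i_0<j$ and $|s|\le N^{K(j-i_0)+1}$. If $\alpha$, $\alpha\,e_{i_0j}(s)$ and $\beta^{\mathsf T}$ are $N$-good, then*
$$\|\alpha\,e_{i_0j}(s)\,\beta-\alpha\beta\|_*\le CN^{-c}\log N.$$

*Proof.* For $1\le i<j$, define
$$H_i=N^{K(j-i)+4i},\qquad\gamma_i=\prod_{i\le k<j}U_{kj}(H_k),$$
and let $\gamma_j=\delta_e$. The factors of $\gamma_i$ commute. We claim that
$$\|\alpha\gamma_i\beta-\alpha\gamma_{i+1}\beta\|_*\le CN^{-c}\log N\qquad(1\le i<j). \tag{3.4}$$

We apply Lemma 3.3 to the pair $(i,j)$ and the measures $\alpha$ and $\gamma_{i+1}\beta$, with the following choices.

| Range of $k$ | $x_k$ | $A_k$ | $y_k$ | $B_k$ |
|---|---|---|---|---|
| $k<i$ | $e_{kj}$ | $N^{K(j-k)-2}$ | $e_{ik}$ | $N^{K(i-k)-2}$ |
| $i<k<j$ | $e_{ik}$ | $N^{K(k-i)-2}$ | $e_{kj}$ | $H_k/N$ |
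| $k>j$ | $e_{ik}$ | $N^{K(k-i)-2}$ | $e_{kj}$ | $N^{K(k-j)-2}$ |

Every $x_k$ is upper triangular, so $\alpha$ has the required almost invariance. In the first and third rows, $y_k$ is lower triangular and commutes with $\gamma_{i+1}$, so the almost invariance of $\gamma_{i+1}\beta$ comes from $\beta$. In the second row it comes from the factor $U_{kj}(H_k)$ of $\gamma_{i+1}$.

All $A_k$ and $B_k$ are at least $N$. In the second row,
$$A_kB_k/N=N^{K(j-i)+4(k-1)}\ge H_i.$$
In the other two rows,
$$A_kB_k/N\ge N^{K(j-i)+2K-5}\ge H_i.$$
So Lemma 3.3 applies for $H=N,2N,4N,\dots,H_i/2$. Summing these $O(\log N)$ estimates, and using $\|\alpha U_{ij}(N)-\alpha\|_1\le1/N$, proves (3.4).

Summing (3.4) over $i$ gives $\|\alpha\gamma_1\beta-\alpha\beta\|_*\le CN^{-c}\log N$. The same estimate holds with $\alpha\,e_{i_0j}(s)$ in place of $\alpha$. It remains to observe that
$$\|e_{i_0j}(s)\gamma_1-\gamma_1\|_1\le2|s|/H_{i_0}\le2N^{-3}.\qquad∎$$

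### 3.4. Proof of Proposition 3.1

For an integer $R\ge1$ and an $n\times n$ matrix $w$, put
$$|w|_R=\max_{a,b}R^{a-b}|w_{ab}|.$$
Then $|ww'|_R\le n|w|_R|w'|_R$. Let $\Omega_R$ be the set of upper unitriangular integer matrices $u$ with $|u|_R\le1$, and let $\pi_R$ be the uniform probability measure on it.

For every upper unitriangular integer matrix $v$,
$$\|\pi_Rv-\pi_R\|_1+\|v\pi_R-\pi_R\|_1\le C|v-1|_R. \tag{3.5}$$
Indeed, put $\eta=n|v-1|_R$. Multiplying $u\in\Omega_R$ by $v$, on either side, changes each entry $u_{ab}$, $a<b$, by an integer of modulus at most $\eta R^{b-a}$. The product can leave $\Omega_R$ only if some $u_{ab}$ takes one of at most $2\eta R^{b-a}$ extreme values, out of $2R^{b-a}+1$ possible ones. This has probability at most $n^2\eta$, which proves (3.5).

Define
$$R_r=2^{Kr^2},\qquad\mu_r=\pi_{R_r}\,\pi_{R_r}^{\mathsf T}.$$
Then $\max_g\mu_r(g)\le1/|\Omega_{R_r}|\to0$.

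Fix a large $r$, and write $N=2^{r^2}$, $R=R_r=N^K$ and $R'=R_{r+1}$. Thus $R'/R=2^{K(2r+1)}$. Using $u^{-1}=\sum_{l<n}(1-u)^l$, we get
$$|u|_R,\ |u^{-1}|_R\le C^r\qquad(u\in\Omega_{R'}). \tag{3.6}$$
Note that $C^r=o(N)$ for every fixed $C$.

Let $u\in\Omega_{R'}$, $a<b$ and $|s|\le N^{K(b-a)-2}$. The matrix $v=u\,e_{ab}(s)\,u^{-1}$ satisfies $|v-1|_R\le C^rN^{-2}$, and $\pi_Ru\,e_{ab}(s)=\pi_Rvu$. By (3.5), all the measures $\pi_Ru$ with $u\in\Omega_{R'}$ are therefore $N$-good once $r$ is large. So is $\pi_{R'}$, because $|e_{ab}(s)-1|_{R'}\le N^{-2}$.

Every $u\in\Omega_{R'}$ is the product of the matrices $e_{ij}(u_{ij})$, $i<j$, taken in order of nonincreasing $j$. The partial products are obtained from $u$ by replacing some entries by zero, so they lie in $\Omega_{R'}$. By (3.6), $|u_{ij}|\le N^{K(j-i)+1}$ for large $r$. We can thus insert the factors one at a time by Lemma 3.4. Whenever $\beta^{\mathsf T}$ is $N$-good, this gives
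$$\|\pi_R\,u\,\beta-\pi_R\,\beta\|_*\le CN^{-c}\log N\qquad(u\in\Omega_{R'}).$$

Now average over $u\in\Omega_{R'}$. Every $v\in\Omega_R$ has $|v-1|_{R'}\le R/R'$, so (3.5) gives $\|\pi_R\pi_{R'}-\pi_{R'}\|_1\le CR/R'$. Hence
$$\|(\pi_{R'}-\pi_R)\beta\|_*\le C\big(N^{-c}\log N+R/R'\big)\le C2^{-r}. \tag{3.7}$$
Finally,
$$\mu_{r+1}-\mu_r=(\pi_{R'}-\pi_R)\pi_{R'}^{\mathsf T}+\big((\pi_{R'}-\pi_R)\pi_R^{\mathsf T}\big)^{\mathsf T}.$$
By (3.7) and (3.1), both terms have $\|\cdot\|_*$-norm at most $C2^{-r}$. ∎

## 4. Failure of approximation

### Proof of Theorem 3(a)

Let $X(\Lambda)$ be one of the three spaces in the statement. For a subgroup $\Lambda_0\subset\Lambda$, the conditional expectation makes $X(\Lambda_0)$ a complemented subspace of $X(\Lambda)$. If the index is finite, $X(\Lambda)$ is a finite direct sum of translates of $X(\Lambda_0)$. The AP passes to complemented subspaces and finite direct sums. It therefore suffices to treat $X=X(\Gamma)$ with $\Gamma=\mathrm{SL}_n(\mathbb Z)$.

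In the two C\*-algebra cases, set $p=\infty$. The hypothesis allows us to choose a finite $q>2+2/(n-2)$ with
$$1/2-1/q\le|1/p-1/2|.$$
Write $\lambda_g$ for the canonical unitaries in $X$, and let $f_g\in X^*$ be the Fourier coefficient functional $f_g(x)=\tau(\lambda_g^*x)$.

**Step 1.** *If $\Phi$ is a bounded bilinear form on $X\times X^*$, then $\varphi(g)=\Phi(\lambda_g,f_g)$ satisfies $[\varphi]_q\le\|\Phi\|$.*

Fix $g,h,\iota$. For finitely supported scalar families $(a_k)$, $(b_k)$ on $\mathbb Z^{n-1}$ and $\theta\in\mathbb T^{n-1}$, put
$$x_\theta=\sum_ka_k\,\mathrm e(k\cdot\theta)\,\lambda_{g\iota(k)h},\qquad y_\theta=\sum_kb_k\,\mathrm e(-k\cdot\theta)\,f_{g\iota(k)h}.$$
Let $F(\xi)=\sum a_k\mathrm e(k\cdot\xi)$ and $G(\xi)=\sum b_k\mathrm e(-k\cdot\xi)$. Multiplication by unitaries is isometric, and the Fourier transform identifies the algebras of $\iota(\mathbb Z^{n-1})$ with those of the torus. Hence
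$$\|x_\theta\|_X=\|F\|_p,\qquad\|y_\theta\|_{X^*}\le\|G\|_{p'}.$$
Integrating $\Phi(x_\theta,y_\theta)$ over $\theta$ gives
$$\Big|\sum_ka_kb_k\,\varphi(g\iota(k)h)\Big|\le\|\Phi\|\,\|F\|_p\,\|G\|_{p'}.$$
So $k\mapsto\varphi(g\iota(k)h)$ has multiplier norm at most $\|\Phi\|$ on $L_p(\mathbb T^{n-1})$, or on $C(\mathbb T^{n-1})$ if $p=\infty$. The same bound then holds on $L_q(\mathbb T^{n-1})$.

**Step 2.** The dual of the projective tensor product $X\widehat\otimes X^*$ is the space of bounded bilinear forms. By Step 1 and the Hahn–Banach theorem,
$$\Big\|\sum_g\nu(g)\,\lambda_g\otimes f_g\Big\|_{X\widehat\otimes X^*}\le\|\nu\|_*.$$
By Proposition 3.1, the tensors $\sum_g\mu_r(g)\,\lambda_g\otimes f_g$ converge in $X\widehat\otimes X^*$. Write their limit as $\sum_jx_j\otimes x_j^*$, with $x_j\to0$ and $\sum_j\|x_j^*\|<\infty$. For a bounded operator $S$ on $X$, put
$$\mathfrak t(S)=\sum_jx_j^*(Sx_j)=\lim_r\sum_g\mu_r(g)\,f_g(S\lambda_g).$$
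The first expression shows that $\mathfrak t$ is continuous for uniform convergence on compact sets. The second gives $\mathfrak t(\mathrm{id})=1$.

Suppose $Sx=\xi(x)y$ has rank one. Then $|f_g(S\lambda_g)|\le\|\xi\|\,|f_g(y)|$. This tends to zero as $g$ leaves finite sets, because finite sums are dense in $X$. Since $\max_g\mu_r(g)\to0$, we get $\mathfrak t(S)=0$. Thus $\mathfrak t$ vanishes on all finite rank operators but not on the identity, and $X$ fails the AP. ∎

### Proof of Theorem 3(b)

We use three published results. A discrete group has property $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ if there is a net $(\varphi_\alpha)$ in its Fourier algebra, tending pointwise to $1$, whose Schur multipliers $(\varphi_\alpha(gh^{-1}))$ are uniformly completely bounded on $S_p$.

- For a discrete amenable group, the norm of $M_\varphi$ on $L_p$ is at most the norm of the associated Schur multiplier on $S_p$ [9, Theorem 2.1].
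- If one lattice in a second countable locally compact group has $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$, then every lattice in that group does [8, Theorem 2.5].
- If $1<p<\infty$ and $L_p(\mathcal L\Lambda)$ has the OAP, then $\Lambda$ has $\mathrm{AP}^{\rm Schur}_{p,\rm cb}$ [8, Corollary 3.13].

By the last two, it suffices to rule out such a net on $\Gamma=\mathrm{SL}_n(\mathbb Z)$. Suppose one exists, with bound $M$, and choose $q$ as in part (a).

Restrict the Schur multiplier of $\varphi_\alpha$ to the rows $g\iota(k)$ and the columns $h^{-1}\iota(k')$. The result is the Toeplitz matrix $(\varphi_\alpha(g\iota(k-k')h))$. The first cited result therefore gives $[\varphi_\alpha]_q\le M$.

Each $\varphi_\alpha$ vanishes at infinity, so $\langle\mu_r,\varphi_\alpha\rangle\to0$ as $r\to\infty$. Hence
$$|\langle\mu_r,\varphi_\alpha\rangle|\le M\sum_{l\ge r}\|\mu_{l+1}-\mu_l\|_*.$$
Fix $r$ so that the right side is at most $1/2$. Since $\mu_r$ has finite support, the left side tends to $1$ along the net. This is a contradiction. ∎

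### Proof of Corollary 4

The exponent $p=4$ satisfies the hypothesis of Theorem 3 for $n\ge4$. The preimage of $\Lambda$ in $\mathrm{SL}_n(\mathbb R)$ is a finitely generated linear group. By Selberg's lemma it has a torsion-free subgroup $\Lambda_0$ of finite index. This subgroup is a lattice in $\mathrm{SL}_n(\mathbb R)$ and embeds in $\Lambda$.

By Borel density, the nontrivial conjugacy classes of $\Lambda$ are infinite, so $\mathcal L\Lambda$ is a factor. A nonzero normal $\ast$-homomorphism $\mathcal L\Lambda\to\mathbb M_d\otimes\mathcal L\Gamma$ is therefore injective and preserves the trace up to a scalar. Compression to the image of the unit, followed by the conditional expectation, makes $L_4(\mathcal L\Lambda_0)$ a completely contractively complemented subspace of $L_4(\mathbb M_d\otimes\mathcal L\Gamma)$. The latter has the CCAP by Theorem 2. So $L_4(\mathcal L\Lambda_0)$ has the CCAP, contradicting Theorem 3(b).

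For $\Lambda=\mathrm{PSL}_n(\mathbb Z)$, the subgroup $\Lambda_0$ has finite index in $\mathrm{SL}_n(\mathbb Z)$. By Theorem 3(a), $L_4(\mathcal L\Lambda)$ fails the AP. By Theorem 2, every complemented subspace of $L_4(\mathcal L\Gamma)$ has it. ∎

## 5. What remains open

We do not prove that the exponent in Theorem 3 is sharp for $n\ge4$. By [14], the OAP for $L_p(\mathcal L\,\mathrm{SL}_n(\mathbb Z))$ at any $p\ne2$ implies a form of the Kakeya conjecture in dimensions at most $(n+1)/2$. Our proof of failure of the Banach space AP uses unipotent elements, so for cocompact lattices we obtain only failure of the OAP.

## References

1. J. De Cannière and U. Haagerup, *Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups*, Amer. J. Math. 107 (1985).
2. P. Enflo, *A counterexample to the approximation problem in Banach spaces*, Acta Math. 130 (1973).
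3. A. M. González-Pérez, J. Parcet, J. Pérez García and S. Wang, *Radial Schur multipliers on trees and the failure of Fourier–Schur transference*, arXiv:2610.15881.
4. S. W. Graham and G. Kolesnik, *Van der Corput's Method of Exponential Sums*, Cambridge University Press, 1991.
5. T. de Laat and M. de la Salle, *Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders*, J. Reine Angew. Math. 737 (2018).
6. T. de Laat and M. de la Salle, *Actions of higher rank groups on uniformly convex Banach spaces*, preprint, 2023.
7. V. Lafforgue, *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).
8. V. Lafforgue and M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).
9. S. Neuwirth and É. Ricard, *Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group*, Canad. J. Math. 63 (2011).
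10. I. Oppenheim, *Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications*, Invent. Math. 234 (2023).
11. N. Ozawa, *Weak amenability of hyperbolic groups*, Groups Geom. Dyn. 2 (2008).
12. J. Parcet, É. Ricard and M. de la Salle, *Fourier multipliers in $\mathrm{SL}_n(\mathbb R)$*, Duke Math. J. 171 (2022).
13. G. Pisier, *Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps*, Astérisque 247 (1998).
14. M. de la Salle, *Kakeya conjecture and high-rank lattice von Neumann algebras*, arXiv:2602.14623.
15. A. Szankowski, *$B(H)$ does not have the approximation property*, Acta Math. 147 (1981).
16. *Sharp exponents for completely bounded Schur approximation on $\mathrm{SL}_3$ groups*, arXiv:2612.13184.
17. *Approximation properties and local matrix structure in noncommutative $L_p$-spaces*, arXiv:2611.40930.
18. OpenAI, *Arithmetic rigidity of lattice von Neumann algebras*, announcement, October 2026; as reported in *Spectral Frontiers*, arXiv:2612.00194.
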